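\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\YY}{\mathcal Y}
\newcommand{\PP}{\mathcal P}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\codim}{\operatorname{codim}}

\title{Pipes Without a Blueprint: Positivity for Products of\\ Double Grothendieck Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

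\begin{document}
\maketitle

\begin{abstract}
We study the product of two double $\beta$-Grothendieck polynomials with different secondary variables, for arbitrary permutations. Our main result is that every structure constant has the shape of a partition function: it is a nonnegative combination of products of five-vertex Boltzmann weights, with one weight for each site of a square grid. This proves and strengthens the triple positivity conjecture of Gao and Xiong. The proof expands a $K$-polynomial one coordinate at a time using mixed Hodge modules, and it also sharpens the positivity theorem of Anderson, Griffeth and Miller in every Lie type. We then prove the sign conjectures of Buch for the quiver coefficients of all quivers without oriented cycles. His finiteness conjecture turns out to hold for rational singularities and to fail in general.
\end{abstract}

\section{Introduction}

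A formula that comes from a lattice model carries more information than a sign. Each state assigns exactly one Boltzmann weight to each site, and that weight depends only on the two spectral parameters meeting there. The partition function is therefore positive in the weights, and no site contributes twice. Before searching for a model that computes some quantity, one can ask whether the quantity has this shape at all.

Brubaker, Frechette, Hardt, Tibor and Weber \cite{BFHTW} realize the double $\beta$-Grothendieck polynomials $\G_w(x;y)$ of all permutations as partition functions. At $q=0$ their nonzero weights are
\begin{equation}\label{weights}
1,\qquad x_i\oplus y_j,\qquad 1+\beta(x_i\oplus y_j),
\end{equation}
where $a\oplus b=a+b+\beta ab$. They raise the hope that such models can reach the Littlewood--Richardson problem for Grothendieck polynomials. Models for structure constants have been found for special classes of permutations \cite{ZJ,WZJ,KZJ,FGX}. In the present paper we show that the structure constants have the predicted shape for \emph{all} permutations.

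We first recall what is known about signs. At $\beta=-1$ the polynomials $\G_w$ represent the structure sheaves of Schubert varieties in the equivariant $K$-theory of the flag variety. Brion \cite{Brion} proved that the nonequivariant structure constants alternate in sign. Graham \cite{Graham} proved positivity in equivariant cohomology, and Anderson \cite{Anderson} refined this to squarefree monomials in the positive roots. Anderson, Griffeth and Miller \cite{AGM} treated equivariant $K$-theory, in terms of the simple roots.

In a lattice model the two factors naturally carry independent spectral parameters. This leads to the problem introduced for factorial Schur functions by Molev and Sagan \cite{MS} (see also \cite{KT}):
\begin{equation}\label{triple}
\G_u(x;y)\,\G_v(x;t)=\sum_w C_{u,v}^w(y,t)\,\G_w(x;t).
\end{equation}
Write
\[
R_{ij}=y_j\ominus t_i=\frac{y_j-t_i}{1+\beta t_i}.
\]
For $\beta=0$, Samuel \cite{Sam24} conjectured that $C^w_{u,v}$ is a polynomial in the $R_{ij}$ with nonnegative coefficients, and Gao and Xiong \cite{GX} proved it. They conjectured the same for general $\beta$ \cite[Conjecture 2.12]{GX}. Their conjecture is known for separated descents \cite{FGX}, and Samuel has recently proved it for Pieri products \cite{Sam26}.

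Two things stand in the way of the general case. The $R_{ij}$ are algebraically dependent, so there are no well-defined coefficients whose signs one could compute by a vanishing theorem. Also, the proof in cohomology degenerates a variety repeatedly, and in $K$-theory one loses control of the singularities. We avoid both problems by degenerating a canonical sheaf instead of a variety, within a class of sheaves supplied by Saito's theory \cite{Sa88,Sa90}. The resulting recursion is modeled on geometric vertex decomposition \cite{KMY}. The use of the $V$-filtration to specialize $K$-classes appears in work of Sch\"urmann \cite{Schurmann}, and the passage to canonical sheaves is due to Brion \cite{Brion}.

The paper is organized as follows. Section~\ref{poly} defines the structure constants and translates them into geometry. Section~\ref{hodge} proves the general expansion of $K$-polynomials, and Section~\ref{families} transfers it to flag varieties. In Section~\ref{evaluate} we deduce our main result.

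\begin{maintheorem}
Let $u,v,w$ be any permutations and put $d=\ell(u)+\ell(v)-\ell(w)$. For $n$ sufficiently large there are nonnegative integers $\nu(S,S')$ such that
\[
C_{u,v}^w(y,t)=\sum_{S,S'}\nu(S,S')\,\beta^{|S|-d}\prod_{(i,j)\in S}R_{ij}\prod_{(i,j)\in S'}(1+\beta R_{ij}),
\]
where $S$ and $S'$ range over disjoint subsets of the $n\times n$ grid with $|S|\ge d$. In particular $C^w_{u,v}\in\Z_{\ge0}[\beta][R_{ij}]$, as Gao and Xiong conjectured, and squarefree monomials in the $R_{ij}$ suffice.
\end{maintheorem}

Thus each site carries one of the three weights \eqref{weights}, evaluated at $x_i=\ominus t_i$. The same section treats several factors, the dual polynomials and other Lie types. Finally, Section~\ref{quiver} turns to another expansion in Grothendieck polynomials and settles Buch's conjectures on quiver coefficients \cite{Buch08}.

We do not obtain a combinatorial Littlewood--Richardson rule. The integers $\nu(S,S')$ are sums of dimensions of vector spaces from Hodge theory, and we have no local description of them.

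\section{Grothendieck Polynomials and Their Mixed Products}\label{poly}

Let $\partial_i$ be the divided difference operator in $x_i$ and $x_{i+1}$.

\begin{definition}[\cite{FK}]
For the longest element $w_0\in S_n$ set $\G_{w_0}(x;y)=\prod_{i+j\le n}(x_i\oplus y_j)$. If $\ell(ws_i)<\ell(w)$, set $\G_{ws_i}=\partial_i\big((1+\beta x_{i+1})\G_w\big)$.
\end{definition}

These polynomials are stable under $S_n\subset S_{n+1}$. If $\beta$ has degree $-1$ and all other variables have degree $1$, then $\G_w$ is homogeneous of degree $\ell(w)$. A homogeneous identity may therefore be checked at $\beta=-1$.

At $\beta=-1$ we use the following dictionary. Let $E=F=\C^n$, with bases $e_i$ and $f_j$. Let tori $T$ and $T'$ scale these bases by characters $\tau_i$ and $\eta_j$. Let $X$ be the variety of flags $V_1\subset\dots\subset V_n=E$, and put
\[
1-x_i=[V_i/V_{i-1}],\qquad 1-t_i=\tau_i^{-1},\qquad 1-y_j=\eta_j^{-1}.
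\]
Then $\G_v(x;t)$ is the class $\OO^v\in K_T(X)$ of the structure sheaf of the opposite Schubert variety $X^v$, which has codimension $\ell(v)$ \cite{FL}.

\begin{lemma}\label{basis}
Let $\Lambda=\Z[\beta^{\pm1}][y,t][(1+\beta t_i)^{-1}]$. The polynomials $\G_w(x;t)$ with $w\in S_n$ are a $\Lambda$-basis for the span of the monomials $x^a$ with $a_i\le n-i$.
\end{lemma}

\begin{proof}
The span contains $\G_{w_0}$ and is preserved by the operators in the definition. After rescaling the variables we may take $\beta=-1$. Then the monomials and the $\G_w$ both map to bases of $K_T(X)$ over the representation ring $R(T)$.
\end{proof}

Choose $n$ so that $u,v,w\in S_n$ and the left side of \eqref{triple} lies in this span. Lemma~\ref{basis} then defines $C_{u,v}^w$. It is independent of $n$ and homogeneous of degree $d$, and at $\beta=-1$ it can be computed in $K_{T\times T'}(X)$.

\begin{example}
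Take $u=v=132$, so that $\G_u(x;y)=x_1\oplus x_2\oplus y_1\oplus y_2$. With $P=(1+\beta R_{11})(1+\beta R_{32})$, the Chevalley formula gives
\[
\G_{132}(x;y)\,\G_{132}(x;t)=\big(R_{11}+(1+\beta R_{11})R_{32}\big)\G_{132}+P\,\G_{231}+P\,\G_{1423}+\beta P\,\G_{2413},
\]
where the polynomials on the right have secondary variables $t$. Since also $P=(1+\beta R_{12})(1+\beta R_{31})$, the integers $\nu(S,S')$ are not unique.
\end{example}

The grid of the Main Theorem is the set of entries of a matrix in $A=\Hom(E,F)$. The coordinate function $\varphi\mapsto f_j^*(\varphi e_i)$ has character
\begin{equation}\label{entry}
\tau_i/\eta_j=1+\beta R_{ij}\qquad(\beta=-1).
\end{equation}
Let $\Omega_u\subset X\times A$ consist of the pairs $(V_\bullet,\varphi)$ such that, for all $i$ and $j$, the map $V_i\to F/\langle f_{j+1},\dots,f_n\rangle$ has rank at most $\#\{a\le i:u(a)\le j\}$. Then $\Omega_u=GL(E)\times^B\overline X_u$, where $B$ is the stabilizer of the standard flag and $\overline X_u\subset A$ is the matrix Schubert variety. The latter has codimension $\ell(u)$ and rational singularities \cite{Fulton}, and its $K$-polynomial is the double Grothendieck polynomial \cite{KM}. Restricting to the fixed points of $X$ shows that
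\begin{equation}\label{omega}
[\OO_{\Omega_u}]=\G_u(x;y)\quad\text{in}\quad K_{T\times T'}(X\times A)=K_{T\times T'}(X).
\end{equation}

\section{Expanding $K$-Polynomials One Coordinate at a Time}\label{hodge}

In this section $T$ is any complex torus and $A=\operatorname{Spec}\C[z_1,\dots,z_m]$ is a representation of $T$, in which the function $z_i$ has weight $a_i$. For an equivariant coherent sheaf or bounded complex on $A$, we write $\KK(\cdot)\in K_T(A)=R(T)$ for its class. For example, the hyperplane $z_i=0$ has class $1-e^{a_i}$.

\begin{definition}
For $d\in\Z$, let $\PP_d(A)$ be the set of finite sums of terms
\[
e^\gamma\prod_{i\in S}(e^{a_i}-1),
\]
where $S\subset\{1,\dots,m\}$ has $|S|\ge d$, and $\gamma$ is a character of $T$ lying in the zonotope $\sum_{i\notin S}[0,1]\,a_i$.
\end{definition}

\begin{theorem}\label{key}
Let $W$ be a smooth $T$-variety of pure dimension $m-d$, let $D\subset W$ be a $T$-stable reduced simple normal crossing divisor, and let $\pi:W\to A$ be projective and equivariant. If $R^i\pi_*\omega_W(D)=0$ for all $i>0$, then
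\[
(-1)^d\,\KK\big(R\pi_*\OO_W(-D)\big)\in\PP_d(A).
\]
\end{theorem}

\subsection{Input from Hodge Theory}

We use right $\mathcal D$-modules on affine space and identify them with their global sections. Say that a filtered $\mathcal D$-module $(M,F_\bullet)$ on $\C^r$ is \emph{of Hodge type} if, after shifting $F$, it is a direct summand of the filtered $\mathcal D$-module underlying an algebraic mixed Hodge module. Put $z=z_r$ and $\partial=\partial/\partial z$. We need the following results of Saito \cite{Sa88,Sa90}, in the conventions of \cite{Schnell}. The first four pass to direct summands.

\begin{enumerate}
\item[(H1)] Each $F_pM$ is finitely generated over the polynomial ring. The module $M$ has an increasing exhaustive filtration $V_\bullet$, indexed by a discrete subset of $\mathbb Q$ and preserved by endomorphisms of $M$. Each $V_c$ is stable under $z\partial$ and under differential operators in the other coordinates. We have $V_cz\subset V_{c-1}$ and $V_c\partial\subset V_{c+1}$, and $z\partial-c$ is nilpotent on $\Gr_cM=V_c/V_{<c}$.
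\item[(H2)] For $c<0$, the map $z:F_p\cap V_c\to F_p\cap V_{c-1}$ is bijective.
\item[(H3)] For $c>-1$, the map $\partial:F_p\Gr_cM\to F_{p+1}\Gr_{c+1}M$ is surjective.
\item[(H4)] For $-1\le c\le0$, the module $\Gr_cM$ with the induced filtration is of Hodge type on $\C^{r-1}$. (These are the nearby and vanishing cycles.)
\item[(H5)] For $W,D,\pi$ as in Theorem~\ref{key}, the direct image $M=\mathcal H^0\pi_+\omega_W(*D)$ is of Hodge type. With $p=-\dim W$ we have $F_{p-1}M=0$, and the natural map $\sigma\mapsto\sigma\otimes1$ identifies $\Theta=H^0(W,\omega_W(D))$ with $F_pM$. (This is strictness of the direct image.)
\end{enumerate}

\subsection{The Expansion}

Take $M$, $p$ and $\Theta$ as in (H5). For a tuple $b=(b_{r+1},\dots,b_m)$ of rational numbers in $[-1,0]$, define
\[
M_b=\Gr_{b_{r+1}}\cdots\Gr_{b_m}M,\qquad \Theta_b=F_pM_b,
\]
where $\Gr_{b_i}$ is taken along $z_i$. By (H4), $M_b$ is of Hodge type on $\C^r$, and $F_{p-1}M_b=0$. For $i>r$, the operator $z_i\partial_i$ induces an endomorphism of $M_b$, and $z_i\partial_i-b_i$ is nilpotent there.

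\begin{lemma}\label{euler}
The $T$-grading of $\Theta$ induces a grading of each $\Theta_b$. If $b$ has length $m$, then $\Theta_b$ is finite dimensional and concentrated in weight $-\sum_ib_ia_i$.
\end{lemma}

\begin{proof}
An element $\xi\in\operatorname{Lie}T$ gives the vector field $\vartheta_\xi=\sum_i\langle a_i,\xi\rangle z_i\partial_i$ on $A$, and a vector field $\xi_W$ on $W$ which is $\pi$-related to it. Vector fields act on top forms from the right by minus the Lie derivative. So for $\sigma\in\Theta$ of weight $\gamma$,
\[
(\sigma\otimes1)\,\vartheta_\xi=(\sigma\xi_W)\otimes1=-\langle\gamma,\xi\rangle\,\sigma\otimes1 .
\]
Thus the weight spaces of $\Theta$ are the joint eigenspaces of the $\vartheta_\xi$.

The operator $\vartheta_\xi$ acts on every $M_b$ and preserves its $V$-filtration along $z_r$. Indeed, by (H1) this holds for the terms with $i\le r$, and also for the terms with $i>r$, which are endomorphisms. By induction each $\Theta_b\cap V_c$ is graded, and $\vartheta_\xi$ acts by $-\langle\gamma,\xi\rangle$ on the weight $\gamma$ part of every $\Theta_b$. If $b$ has length $m$, the only eigenvalue of $\vartheta_\xi$ on $M_b$ is $\sum_ib_i\langle a_i,\xi\rangle$. This determines $\gamma$. Finite dimensionality is (H1) for $r=0$.
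\end{proof}

\begin{proposition}\label{expansion}
With $b$ running over rational points of $[-1,0]^m$,
\[
\KK(\Theta)=\sum_b(\dim\Theta_b)\,e^{-\sum_ib_ia_i}\prod_{i\,:\,b_i=0}(1-e^{a_i}).
\]
The sum is finite, and $\Theta_b\neq0$ only if at least $d$ of the $b_i$ are zero.
\end{proposition}

\begin{proof}
Let $b=(b_{r+1},\dots,b_m)$ and $z=z_r$. Since $F_{p-1}M_b=0$, property (H3) gives $F_p\Gr_cM_b=0$ for $c>0$. Hence $\Theta_b\subset V_0$.

Put $\Theta'=\Theta_b\cap V_{<0}$. Then $\Theta_b/\Theta'=\Theta_{(0,b)}$, and this quotient is killed by $z$. By (H2), $z$ is injective on $\Theta'$, with image $\Theta_b\cap V_{<-1}$. So $\Theta'/\Theta'z$ has a finite filtration with quotients $\Theta_{(c,b)}$ for $-1\le c<0$. Writing $\KK_r$ for classes on $\C^r$, we obtain
\[
\KK_r(\Theta_b)=(1-e^{a_r})\,\KK_{r-1}(\Theta_{(0,b)})+\sum_{-1\le c<0}\KK_{r-1}(\Theta_{(c,b)}).
\]
Iterating and applying Lemma~\ref{euler} proves the formula.

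The support of $\Theta_{(0,b)}$ has dimension at most that of $\Theta_b$. For $c<0$, a nonzero $\Theta_{(c,b)}$ has support of strictly smaller dimension, because $z$ is a nonzerodivisor on $\Theta'$. The support of $\Theta$ has dimension at most $m-d$. So at most $m-d$ of the $b_i$ are negative when $\Theta_b\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
By Grothendieck duality and the vanishing hypothesis,
\[
R\pi_*\OO_W(-D)\cong R\mathcal Hom(\Theta,\omega_A)[d].
\]
On classes, the functor $R\mathcal Hom(\,\cdot\,,\omega_A)$ inverts all characters and multiplies by $e^{a_1+\dots+a_m}$. Proposition~\ref{expansion} therefore gives
\[
(-1)^d\,\KK\big(R\pi_*\OO_W(-D)\big)=\sum_b(\dim\Theta_b)\,e^{\sum_{b_i<0}(1+b_i)a_i}\prod_{b_i=0}(e^{a_i}-1).
\]
When $\Theta_b\neq0$, the exponent is a character by Lemma~\ref{euler}. It lies in the zonotope of the $a_i$ with $b_i<0$.
\end{proof}

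\begin{example}
Fractional $b$ do occur. Let $\pi:\C\to\C$ be $s\mapsto s^k$, with $D=0$. Then $\Theta$ is free on the forms $s^{j-1}ds$ for $1\le j\le k$, and the $j$th form spans $\Theta_{-j/k}$.
\end{example}

In our main application the fractions can be removed.

\begin{lemma}\label{unimodular}
Suppose each $a_i$ is a difference of two members of a fixed basis of the character lattice. Then every element of $\PP_d(A)$ is a sum of terms $\prod_{i\in S}(e^{a_i}-1)\prod_{i\in S'}e^{a_i}$, with $S\cap S'=\emptyset$ and $|S|\ge d$.
\end{lemma}

\begin{proof}
The $a_i$ are the columns of the incidence matrix of a directed graph, which is totally unimodular. If $\gamma$ is integral, the polytope $\{c\in[0,1]^{S^c}:\sum c_ia_i=\gamma\}$ therefore has integral vertices. Take $S'$ to be the support of a vertex.
\end{proof}

\begin{corollary}
If a $T$-stable subvariety $Y\subset A$ of codimension $d$ has rational singularities, then $(-1)^d\KK(\OO_Y)\in\PP_d(A)$.
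\end{corollary}

\begin{proof}
Apply Theorem~\ref{key} to an equivariant resolution, with $D=0$. The hypothesis is Grauert--Riemenschneider vanishing.
\end{proof}

With Lemma~\ref{unimodular}, this gives a formula of pipe dream shape for any such variety of matrices or quiver representations, without a Gr\"obner basis.

\section{Moving Families on Flag Varieties}\label{families}

Now let $X=G/B$ for a connected reductive group $G$, with opposite Borel subgroup $B^-$. Let $X_w$ be the $B$-stable Schubert variety of dimension $\ell(w)$, and $X^v$ the $B^-$-stable one of codimension $\ell(v)$. Write $\OO_w,\OO^v$ for the classes of their structure sheaves, and $\II_w,\II^v$ for the classes of the ideal sheaves of their boundaries. These are dual bases \cite{GK}:
\[
\chi(\OO^v\cdot\II_w)=\chi(\II^v\cdot\OO_w)=\delta_{v,w}.
\]
Let $Z_w\to X_w$ and $Z^v\to X^v$ be Bott--Samelson resolutions, equivariant for $B$ and $B^-$ respectively. Their boundaries are simple normal crossing divisors. The derived direct images of $\OO_{Z_w}$ and $\OO_{Z_w}(-\partial Z_w)$ have classes $\OO_w$ and $\II_w$, and likewise for $Z^v$ \cite{BrionLectures,BK}. The same facts hold for partial flag varieties.

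\begin{lemma}\label{vanishing}
Let $Z$ be a Bott--Samelson variety, $W$ a smooth variety, and $h:W\to Z$ a morphism such that $D=h^*\partial Z$ is a reduced simple normal crossing divisor. Let $\pi:W\to A$ be projective, and suppose $(h,\pi)$ is generically finite on each component of $W$. Then $R^i\pi_*\omega_W(D)=0$ for $i>0$.
\end{lemma}

\begin{proof}
The variety $Z$ is a tower of $\mathbb P^1$-bundles, and its boundary is made of one section from each stage. By induction it has an ample effective divisor $H$ with support $\partial Z$. For small rational $\epsilon>0$, the divisor $\epsilon h^*H$ is $\pi$-nef and $\pi$-big, and it rounds up to $D$. Apply the relative Kawamata--Viehweg vanishing theorem \cite[Theorem 1-2-3]{KMM}.
\end{proof}

In what follows, $\mathbf T$ is a torus acting on $X$ through $B\cap B^-$.

\begin{definition}
A \emph{moving family} over a representation $A$ of $\mathbf T$ is a smooth equidimensional $\mathbf T$-variety $\YY$ with a projective equivariant map $f:\YY\to X\times A$, such that
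\begin{itemize}
\item the projection $\YY\to X$ is smooth;
\item for each $x\in X$, the map $\YY_x\to A$ is generically finite on every component of the fiber $\YY_x$.
\end{itemize}
Its \emph{codimension} is $\dim X+\dim A-\dim\YY$. Its \emph{class} is $f_*[\OO_\YY]\in K_{\mathbf T}(X\times A)=K_{\mathbf T}(X)$.
\end{definition}

The fiber product over $X$ of moving families over $A_1$ and $A_2$ is a moving family over $A_1\oplus A_2$. Codimensions add, and by flat base change classes multiply.

\begin{theorem}\label{moving}
Let $\kappa$ be the class of a moving family over $A$ of codimension $c$, and put $d=c+\ell(v)-\ell(w)$. Then the coefficient of $\OO^w$ in $\kappa\cdot\OO^v$ lies in $(-1)^d\PP_d(A)$. So does the coefficient of $\II^w$ in $\kappa\cdot\II^v$.
\end{theorem}

\begin{proof}
The first coefficient is $\chi(\kappa\cdot\OO^v\cdot\II_w)$. Since $\mathfrak b+\mathfrak b^-=\mathfrak g$, the maps $Z^v\to X$ and $Z_w\to X$ are transverse, and they remain so on all boundary strata. Hence $R=Z^v\times_XZ_w$ is empty or smooth of dimension $\ell(w)-\ell(v)$, and both boundaries pull back to reduced simple normal crossing divisors on $R$. If $D_R$ is the pullback of $\partial Z_w$, then $[\OO_R(-D_R)]$ pushes forward to $\OO^v\cdot\II_w$.

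Let $W=\YY\times_XR$, let $D$ be the pullback of $D_R$, and let $\pi:W\to A$ be the projection. The map $W\to R$ is smooth. So $W$ is smooth of dimension $\dim A-d$, and $D$ has simple normal crossings. Flat base change and the projection formula give
\[
\KK\big(R\pi_*\OO_W(-D)\big)=\chi(\kappa\cdot\OO^v\cdot\II_w).
\]

The map $R\to Z_w$ is injective away from the pullback of $\partial Z^v$, hence on a dense open set. The map $W\to R\times A$ is generically finite on each component, by the definition of a moving family. Since $W\to R$ is open, $W\to Z_w\times A$ is generically finite on each component. Lemma~\ref{vanishing} now supplies the hypothesis of Theorem~\ref{key}, which gives the claim.

The second coefficient is $\chi(\kappa\cdot\II^v\cdot\OO_w)$. The same proof applies with the roles of $Z^v$ and $Z_w$ exchanged.
\end{proof}

\section{Evaluating the Structure Constants}\label{evaluate}

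\subsection{Proof of the Main Theorem}

\begin{proof}
Use the notation of Section~\ref{poly}, with $\mathbf T=T\times T'$ and $A=\Hom(E,F)$. Choose a projective resolution $\widetilde X_u\to\overline X_u$ that is equivariant for $B\times T'$, and put $\YY=GL(E)\times^B\widetilde X_u$. This is a fiber bundle over $X$ whose fibers map birationally onto their images in $A$. So it is a moving family of codimension $\ell(u)$. Because $\overline X_u$ has rational singularities, \eqref{omega} shows that its class is $\G_u(x;y)$.

By Theorem~\ref{moving}, $(-1)^dC_{u,v}^w\in\PP_d(A)$ at $\beta=-1$. By \eqref{entry}, the weights of $A$ satisfy the hypothesis of Lemma~\ref{unimodular}, and $e^{a_{ij}}-1=\beta R_{ij}$. Hence at $\beta=-1$ the coefficient $C_{u,v}^w$ is a sum of terms
\[
\beta^{-d}\prod_{S}\beta R_{ij}\prod_{S'}(1+\beta R_{ij}),\qquad S\cap S'=\emptyset,\quad|S|\ge d.
\]
Both sides are homogeneous of degree $d$, so the identity holds for all $\beta$.
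\end{proof}

\subsection{Variations and Specializations}

Taking fiber products of moving families gives the same result for any number of factors.

\begin{corollary}
The coefficient of $\G_w(x;t)$ in $\G_{u_1}(x;y^1)\cdots\G_{u_k}(x;y^k)\,\G_v(x;t)$ has the form given in the Main Theorem, with $d=\sum_l\ell(u_l)+\ell(v)-\ell(w)$ and one site of parameter $y^l_j\ominus t_i$ for each triple $(i,j,l)$.
\end{corollary}

The dual polynomials $\mathcal H_v=\sum_{v\le v'\in S_n}\beta^{\ell(v')-\ell(v)}\G_{v'}$ studied in \cite{BFHTW} represent the classes $\II^v$ at $\beta=-1$. The second half of Theorem~\ref{moving} therefore gives the following.

\begin{corollary}
In $K_{T\times T'}(X)$, the coefficient of $\mathcal H_w(x;t)$ in $\G_u(x;y)\,\mathcal H_v(x;t)$ has the form given in the Main Theorem, with $\beta=-1$.
\end{corollary}

Setting $y=t=0$ in the Main Theorem recovers Brion's signs in type $A$. Setting $z_i=\ominus t_i$ turns $R_{ij}$ into $z_i\oplus y_j$, so $C^w_{u,v}$ becomes a polynomial in $\beta,z,y$ with nonnegative coefficients. At $\beta=0$ and $y=0$ this is Kirillov's conjecture on skew divided differences \cite{Kirillov}, proved in \cite{GX}. We thus obtain its $K$-theoretic counterpart.

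\subsection{Other Lie Types}

Let $G$ be an adjoint group with positive roots $\Phi^+$, and write $\OO^u\cdot\OO^v=\sum_wp_{u,v}^w\OO^w$ in the equivariant $K$-theory of $G/B$.

\begin{theorem}
With $d=\ell(u)+\ell(v)-\ell(w)$, the element $(-1)^dp_{u,v}^w$ is a sum of terms
\[
e^{-\gamma}\prod_{\alpha\in S}(e^{-\alpha}-1),
\]
where $S\subset\Phi^+$ and $\gamma$ is a point of the root lattice in $\sum_{\alpha\in\Phi^+\setminus S}[0,1]\alpha$. In type $A$ it is a sum of squarefree monomials in the elements $e^{-\alpha}-1$, $\alpha\in\Phi^+$.
\end{theorem}

\begin{proof}
Let $U$ be the unipotent radical of $B$, identified with $A=\operatorname{Lie}U$ by the exponential map. Its coordinates have weights $-\alpha$ for $\alpha\in\Phi^+$. Let $\theta:Z^u\to X$ be the Bott--Samelson map, and put $\YY=U\times Z^u$ and $f(g,z)=(g\theta(z),g)$.

Since $\operatorname{Lie}U+\mathfrak b^-=\mathfrak g$, both $\YY$ and the components of $U\times\partial Z^u$ are smooth over $X$. So the complement of $U\times\partial Z^u$ is dense in each fiber $\YY_x$, and on this complement the map $\YY_x\to U$ is injective. Thus $\YY$ is a moving family of codimension $\ell(u)$. Restricting to $1\in U$ shows that its class is $\OO^u$. Apply Theorem~\ref{moving}, and in type $A$ also Lemma~\ref{unimodular}.
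\end{proof}

Expanding in simple roots recovers the positivity of $p^w_{u,v}$ proved in \cite{AGM}. The type $A$ statement is the $K$-theoretic form of Anderson's refinement \cite{Anderson}.

\section{Signs of Quiver Coefficients}\label{quiver}

This section uses Lemma~\ref{vanishing}, but not Hodge modules. Throughout, $\beta=-1$.

For a partition $\lambda$ and bundles $E=\sum L_a$ and $M=\sum L'_l$, let $G_\lambda(E-M)$ be the stable double Grothendieck polynomial evaluated at $x_a=1-L_a^{-1}$ and $y_l=1-L'_l$. We use the following facts from \cite{BuchLR,BuchQ}.
\begin{itemize}
\item $G_\lambda(E-M)$ depends only on $E-M$ modulo trivial bundles, and it equals $G_{\lambda'}(M^\vee-E^\vee)$. It has degree at most $\lambda_1$ in each $L_a^{-1}$.
\item $G_\lambda(E)$ vanishes if $\lambda$ has more than $\operatorname{rank}E$ rows. Otherwise its lowest term is the Schur polynomial $s_\lambda(x)$, and its coefficients in degree $k$ have sign $(-1)^{k-|\lambda|}$.
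\end{itemize}

Fix a quiver without oriented cycles, with vertices $1,\dots,r$ numbered so that every arrow increases the index. Choose vector spaces $E_i$ of dimensions $e_i$, and put
\[
M_i=\bigoplus_{j\to i}E_j,\qquad V=\bigoplus_i\Hom(M_i,E_i),\qquad \mathbf G=\prod_iGL(E_i).
\]
For a sequence $\mu=(\mu_1,\dots,\mu_r)$ of partitions in which $\mu_i$ has at most $e_i$ rows, put $G_\mu=\prod_iG_{\mu_i}(E_i-M_i)$. Filter $R(\mathbf G)$ by order of vanishing at the identity. The $G_\mu$ with $|\mu|=k$ give a basis of the $k$th graded piece. So a closed irreducible $\mathbf G$-stable subvariety $\Omega\subset V$ has a unique expansion
\[
[\OO_\Omega]=\sum_\mu c_\mu(\Omega)\,G_\mu
\]
in the completion. The integers $c_\mu(\Omega)$ are Buch's \emph{quiver coefficients} \cite{Buch08}.

Buch conjectured that only finitely many are nonzero, that those with $|\mu|=\codim\Omega$ are nonnegative, and that they alternate in sign if $\Omega$ has rational singularities. The cases known to us are equioriented quivers of type $A$ \cite{KMS,BuchAlt,Miller} and quivers of type $A_3$ \cite{Buch08}, together with finiteness for Dynkin orbit closures with rational singularities \cite{Buch08}.

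\begin{theorem}\label{buch}
Let $\Omega$ have codimension $c$.
\begin{enumerate}
\item[(a)] If $|\mu|=c$, then $c_\mu(\Omega)\ge0$.
\item[(b)] If $\Omega$ has rational singularities, then $(-1)^{|\mu|-c}c_\mu(\Omega)\ge0$ for all $\mu$.
\item[(c)] If $\Omega$ has rational singularities, then only finitely many $c_\mu(\Omega)$ are nonzero.
\end{enumerate}
\end{theorem}

\subsection{Transfer to a Product of Grassmannians}

In the equioriented case, Buch, Sottile and Yong \cite{BSY} identified quiver coefficients with Schubert structure constants. In general we use a quiver flag variety \cite{Craw} and Kapranov's resolution of the diagonal \cite{Kapranov}.

Fix $N\ge\max e_i$. Starting from a point $\MM_0$, let $\MM_i\to\MM_{i-1}$ be the Grassmann bundle of rank $e_i$ quotients $E_i$ of $H_i=M_i\oplus\OO^N$, with kernel $K_i$. Here we use the same letters for representations and the associated bundles. By induction, $H_i$ and $E_i$ are globally generated.

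The smooth projective variety $\MM=\MM_r$ is the quotient of an open subset of $V\times\bigoplus_i\Hom(\C^N,E_i)$ by a free action of $\mathbf G$. So $\Omega$ determines a subvariety $\Omega'\subset\MM$ of codimension $c$, with $[\OO_{\Omega'}]=\sum_\mu c_\mu(\Omega)G_\mu$ in $K(\MM)$. If $\Omega$ has rational singularities, so does $\Omega'$.

Let $n_i=\operatorname{rank}H_i$. Let $P$ be the product of the Grassmannians of subspaces $K_i^0\subset\C^{n_i}$ of codimension $e_i$. Then $\dim P=\dim\MM$. Define $\Phi:K(\MM)\to K(P)$ by
\[
\Phi(\alpha)=\operatorname{pr}_{P*}\Big(\alpha\cdot\prod_i\lambda_{-1}(K_i^0\otimes E_i^\vee)\Big).
\]
This map preserves the filtration by codimension of support, since the product in the formula lies in the filtration step of codimension $\dim P$.

\begin{lemma}\label{transfer}
If every $\mu_i$ has at most $n_i-e_i$ columns, then $\Phi(G_\mu)$ is the Schubert class $\OO^\mu$ of $P$. Otherwise $G_\mu=0$ in $K(\MM)$.
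\end{lemma}

\begin{proof}
We have $G_{\mu_i}(E_i-M_i)=G_{\mu_i'}(K_i^\vee)$. This vanishes if $\mu_i$ has too many columns. Otherwise it is an integer combination of Schur functors $S^\lambda K_i$, with $\lambda$ in the $(n_i-e_i)\times e_i$ rectangle. For $\lambda$ and $\rho$ in this rectangle, Bott's theorem \cite{Kapranov} shows that the pushforward along $\MM_i\to\MM_{i-1}$ satisfies
\begin{equation}\label{bott}
[S^\lambda K_i\otimes S^{\rho'}E_i^\vee]\longmapsto(-1)^{|\lambda|}\delta_{\lambda,\rho}.
\end{equation}
Also $\lambda_{-1}(K_i^0\otimes E_i^\vee)=\sum_\rho(-1)^{|\rho|}S^\rho K_i^0\otimes S^{\rho'}E_i^\vee$. So multiplying by this class and pushing forward replaces $S^\lambda K_i$ by $S^\lambda K_i^0$. Doing this for $i=r,\dots,1$ gives $\prod_iG_{\mu_i'}\big((K_i^0)^\vee\big)=\OO^\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{buch}(a) and (b)]
Given $\mu$, take $N$ so large that it fits in the rectangles. By Lemma~\ref{transfer}, $c_\mu(\Omega)$ is the coefficient of $\OO^\mu$ in $\Phi[\OO_{\Omega'}]$.

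Let $\psi:\widetilde\Omega\to\Omega'$ be a projective resolution, and put $\Sigma=\bigoplus_i\Hom(\C^{n_i},H^0(\MM,H_i))$. Consider the triples $(p,K^0,s)\in\widetilde\Omega\times P\times\Sigma$ such that $s_i(K_i^0)\subset K_i$ at $p$ for all $i$. Since the $H_i$ are globally generated, these triples form a vector bundle over $\widetilde\Omega\times P$. Its fiber $Y$ over a general $s$ is smooth, and it is the zero scheme of a regular section of $\bigoplus_i\Hom(K_i^0,E_i)$. Hence the projection $q:Y\to P$ satisfies
\[
q_*[\OO_Y]=\Phi\big(\psi_*[\OO_{\widetilde\Omega}]\big),\qquad \dim Y=\dim P-c.
\]

Consider the triples for which $\psi$ is an isomorphism near $p$ and every $s_i:\C^{n_i}\to H_i$ is invertible at $p$. They form a nonempty open subset of an irreducible variety, so they are dense in $Y$ for general $s$. On this subset $q$ is injective. Indeed, the image of $p$ in $\MM_{i-1}$ determines $H_i$ and $s_i$, and then $K_i=s_i(K_i^0)$ determines the image of $p$ in $\MM_i$.

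We finish with Brion's argument. Let $Z\to P$ be a general translate of a Bott--Samelson resolution of the Schubert variety dual to $\OO^\mu$. By Kleiman's theorem, $W=Y\times_PZ$ is empty or smooth of dimension $|\mu|-c$. Moreover, $\partial Z$ pulls back to a reduced simple normal crossing divisor $D$, and $W\to Z$ is generically finite on each component. Apply Lemma~\ref{vanishing} with $A$ a point. By Serre duality, the coefficient of $\OO^\mu$ in $q_*[\OO_Y]$ is
\[
\chi(\OO_W(-D))=(-1)^{|\mu|-c}\,h^0(\omega_W(D)).
\]
For rational singularities $\psi_*[\OO_{\widetilde\Omega}]=[\OO_{\Omega'}]$, which proves (b). In general these two classes differ by a class supported in codimension greater than $c$. The difference does not affect coefficients with $|\mu|=c$, which proves (a).
\end{proof}

\subsection{Finiteness}

\begin{proof}[Proof of Theorem \ref{buch}(c)]
We show by induction on $r$ that any $f=\sum c_\mu G_\mu\in R(\mathbf G)$ for which all $(-1)^{|\mu|}c_\mu$ have the same weak sign has a finite expansion. By (b), this suffices.

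Let $R'$ be the representation ring for the first $r-1$ vertices, and write $\mu=(\mu^-,\lambda)$. Let $b_1,\dots,b_{e_r}$ be the inverses of the characters in $E_r$. Expanding only in the first $r-1$ vertices, we can write
\[
f=\sum_{\mu^-}f_{\mu^-}(b)\,G_{\mu^-},
\]
where each $f_{\mu^-}$ is a Laurent polynomial. We claim that $f_{\mu^-}$ is a polynomial and that only finitely many $c_{\mu^-,\lambda}$ are nonzero for each $\mu^-$.

Use induction on $|\mu^-|$. The difference $G_\lambda(E_r-M_r)-G_\lambda(E_r)$ is a polynomial in $b$ whose coefficients vanish at the identity. So $f_{\mu^-}$ equals $\sum_\lambda c_{\mu^-,\lambda}G_\lambda(E_r)$ plus contributions from smaller $|\mu^-|$, and the latter are polynomial by induction. Now set every $b_a=1+z$. Each $(-1)^{|\lambda|}G_\lambda(E_r)$ becomes a polynomial in $z$ with nonnegative coefficients and order $|\lambda|$. Thus $\sum_\lambda c_{\mu^-,\lambda}G_\lambda(E_r)$ becomes a power series with coefficients of one sign and no cancellation. It is also a Laurent polynomial in $1+z$. A pole at $z=-1$ would make its coefficients eventually alternate, so it is a polynomial. The sum over $\lambda$ is therefore finite, and the claim follows.

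Hence $f$ is a symmetric polynomial in $b$ over $R'$. Choose $N$ so large that $f$ has degree at most $k=n_r-e_r$ in each $b_a$. Let $L$ be the free $R'$-module with basis $S^{\rho'}E_r^\vee$, for $\rho'$ in the $e_r\times k$ rectangle. It contains $f$, and it contains $G_\lambda(E_r-M_r)$ for $\lambda$ in the same rectangle.

Pair two elements of $L$ by multiplying them and pushing forward equivariantly along the Grassmannian of quotients of $M_r\oplus\C^N$. The $G_{\lambda'}(K_r^\vee)$ and the Schur functors of $K_r$ in \eqref{bott} span the same lattice. So by \eqref{bott}, the pairing matrix between the $G_\lambda(E_r-M_r)$ and the basis of $L$ is invertible over $\Z$. It follows that the $G_\lambda(E_r-M_r)$ are also a basis of $L$.

Therefore $f$ is a finite sum $\sum_\lambda f^\lambda G_\lambda(E_r-M_r)$ with $f^\lambda\in R'$. Each $f^\lambda=\sum_{\mu^-}c_{\mu^-,\lambda}G_{\mu^-}$ has a finite expansion by the induction on $r$.
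\end{proof}

\begin{example}
Finiteness fails without a hypothesis on the singularities. Take three arrows from vertex $1$ to vertex $2$, with $e_1=e_2=1$, and let $\Omega\subset\C^3$ be the cone over an irreducible plane quartic. With $a=E_1^{-1}$ and $b=E_2^{-1}$ we have $[\OO_\Omega]=1-(b/a)^4$. The polynomial $G_{(k)}(E_2-M_2)$ has degree $k$ in $b$, and
\[
G_{(4)}(E_2-M_2)=(1-b)(1-b/a)^3.
\]
So the coefficient of $G_{(4)}(E_2-M_2)$ in $[\OO_\Omega]$ is $-a^{-1}=-\sum_{j\ge0}G_{(j)}(E_1)$, which has infinitely many terms.
\end{example}

\end{document}
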